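\documentclass[a4paper]{article}
\usepackage{mathptmx}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem*{TA}{Theorem~A}
\newtheorem*{TB}{Theorem~B}

\numberwithin{equation}{section}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\av}[1]{\langle#1\rangle}
\newcommand{\HH}{\mathbf H^2}
\newcommand{\PP}{\mathcal P}
\DeclareMathOperator{\inj}{inj}

\begin{document}

\title{On maximal potentials for higher Schr\"odinger eigenvalues on surfaces of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We maximise the $k$th eigenvalue of $(-\Delta_g+V)$ over potentials with zero mean or, equivalently, the $k$th Laplace eigenvalue in a conformal class. The surface is a hyperbolic expander of large genus $\gamma$, such as a random surface or a congruence cover. We compute the large genus limit of the supremum to all orders in $k/\gamma$: up to an exponentially small error, it is given by the hyperbolic metric itself. This fails once $k/\gamma$ exceeds an explicit threshold.
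\end{abstract}

\section{Introduction}
Let $(M,g)$ be a closed connected orientable Riemannian surface of area $A$. Write $\lambda_0(V)<\lambda_1(V)\leqslant\ldots$ for the eigenvalues of $(-\Delta_g+V)$, and $L^\infty_0(M)$ for the space of bounded potentials with zero mean. We study the quantities
$$
\Lambda_k(M)=A\cdot\sup\{\lambda_k(V):V\in L^\infty_0(M)\},\qquad k\geqslant 1.
$$
By~\cite{GNS,KNPP2} they form the {\it conformal spectrum} of $M$. In other words, $\Lambda_k(M)$ is also the supremum of the $k$th Laplace eigenvalue over unit area metrics conformal to $g$.

The basic question is whether good potentials spread over the surface or concentrate at points. For sequences of $\lambda_1$-extremal potentials this alternative was established by Kokarev~\cite{Ko}, who asked what happens for maximising sequences. It is now known~\cite{Pe,KNPP2} that either $\Lambda_k$ is attained, or $\Lambda_k=\Lambda_{k-1}+8\pi$, which corresponds to a round sphere bubbling off. The values of $\Lambda_k$ with $k\geqslant 2$ have been found for the sphere~\cite{KNPP1}, for the projective plane~\cite{Ka}, and, when $k=2$, for some tori~\cite{Pi,Kang}. In each of these cases spheres do bubble off, and the constant curvature metric is not maximal.

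When the genus $\gamma$ is large, the known estimates are much less precise. Hassannezhad~\cite{Ha}, refining Korevaar's inequality~\cite{Kor}, proved that $\Lambda_k\leqslant C(\gamma+k)$. For $k=1$, Ros~\cite{Ros} obtained the upper bound $(4(3-\sqrt5)\pi+o(1))\gamma$, while the hyperbolic surfaces of Hide and Magee~\cite{HM} have $\lambda_1(0)A=(\pi+o(1))\gamma$.

Here we find sharp asymptotics of $\Lambda_k$ for typical conformal classes, when $k$ is a small multiple of the genus. Given $\beta\in(0,1/4]$, call a sequence of closed hyperbolic surfaces $(M_j,g_j)$ of areas $A_j$ {\it $\beta$-admissible} if
\begin{itemize}
\item[(a)] the first positive Laplace eigenvalue of each $M_j$ is at least $\beta$;
\item[(b)] the injectivity radii of the $M_j$'s have a positive lower bound;
\item[(c)] for every $R$ the set $\{x\in M_j:\inj(x)<R\}$ has area $o(A_j)$.
\end{itemize}
Condition~(c) is the Benjamini--Schramm convergence to the hyperbolic plane $\HH$. Random surfaces and congruence covers provide examples, see Sect.~\ref{examples}. The answer is expressed through the integrated Plancherel density of $\HH$,
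$$
\PP\Big(\frac14+r^2\Big)=\frac1{2\pi}\int_0^rs\tanh(\pi s)\,ds,\qquad
\PP(\lambda)=0\quad\text{for }\lambda\leqslant\frac14.
$$
For $t>0$ let $\Theta(t)$ be the solution of $\PP(\Theta(t))=t$. Near zero it is a power series in $t^{2/3}$,
\begin{equation}
\label{series}
\Theta(t)=\frac14+(6t)^{2/3}+\frac{2\pi^2}{15}(6t)^{4/3}+\ldots
\end{equation}

\begin{TA}
For every $\beta$ there are constants $c,t_0>0$ with the following property. Let $(M_j)$ be a $\beta$-admissible sequence, and let $k_j$ be integers with $k_j/A_j\to t\in(0,t_0]$. Then
$$
\Theta(t)\leqslant\liminf_{j\to\infty}\frac{\Lambda_{k_j}(M_j)}{A_j}
\leqslant\limsup_{j\to\infty}\frac{\Lambda_{k_j}(M_j)}{A_j}
\leqslant\Theta(t)+\exp(-ct^{-1/6}).
$$
\end{TA}

The number $\Theta(t)$ is the limit of the $k_j$th eigenvalues of the hyperbolic metrics, so the content of the theorem is the upper bound. It says that no potential and no conformal change of the metric can improve any coefficient of the series~\eqref{series}. No regularity or size restriction is imposed on the competitors. We do not know whether the exponentially small term can be removed. On the other hand, a bound on $t$ is necessary: for $t>t_*\approx 8.4\cdot10^{-4}$ bubbling does strictly better than the hyperbolic metric, see Prop.~\ref{threshold}.

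The second result concerns all metrics that do as well as the hyperbolic one, and in particular maximising sequences. For a smooth function $\omega>0$ we write $\lambda_k(\omega g)$ for the Laplace eigenvalues of the metric $\omega g$.

\begin{TB}
In the setting of Theorem~A, let $\omega_j>0$ be smooth functions on $M_j$ with mean value one such that $\liminf\lambda_{k_j}(\omega_jg_j)\geqslant\Theta(t)$. Then
$$
\limsup_{j\to\infty}\frac1{A_j}\int_{M_j}\abs{e^{\Delta_{g_j}}\omega_j-1}\mathit{dVol}_{g_j}
\leqslant\exp(-ct^{-1/6}).
$$
\end{TB}

Thus, after smoothing at the unit scale, the area is almost uniformly distributed. In particular, only an exponentially small fraction of it can concentrate at $o(A_j)$ points.

The proof compares two effects of a perturbation of a constant potential. Let its size be $\varepsilon$, and consider the energy level $1/4+r^2$. At second order the perturbation pushes the bottom of the spectrum down, and this brings about $r\varepsilon^2A$ additional eigenvalues below the level. At first order it mixes the low eigenfunctions, and may expel some eigenvalues. The spectral gap shows that at most about $r^2\varepsilon^2A$ are lost in this way, up to a logarithmic factor. For small $r$ the gain exceeds the loss. Regions where the potential is large are cut out beforehand, since they carry enough eigenvalues of their own.

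Several ingredients have known models. Transplanting a truncated potential to the sphere, as in Lemma~\ref{cut}, is used by Kang~\cite[Sect.~3]{Kang} on tori. Lemma~\ref{mixing} is an off-diagonal relative of the quantum variance bound of Le~Masson and Sahlsten~\cite{LS}, and the count in Sect.~\ref{count} is a Birman--Schwinger argument. For sums of eigenvalues in Euclidean space, perturbations of a constant background are studied in~\cite{FLLS}.

\section{Preliminaries}
\label{prems}
\subsection{Notation. Known facts}
We set $D=-\Delta_g$, omit the area element from integrals, and write $\abs{S}$ for the area of a set $S$. Its open $s$-neighbourhood is denoted by $S_s$. The letters $C$ and $c$ stand for positive constants that depend at most on $\beta$ and may change from line to line.

For $W\in L^\infty(M)$ let $N(W)$ be the index of the quadratic form
$$
Q_W(u)=\int_M\abs{\nabla u}^2-Wu^2,
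$$
and let $N(W,\Omega)$ be its index on $H^1_0(\Omega)$. If $\lambda\leqslant\lambda_k(\omega g)$, then $N(\lambda\omega)\leqslant k$, because the Dirichlet integral is conformally invariant. The equivalence mentioned in the introduction, see~\cite{GNS} and~\cite[Sect.~2.2]{KNPP2}, states that
\begin{equation}
\label{equiv}
\Lambda_k(M)=\sup\Big\{\int_MW:W\in L^\infty(M),\ N(W)\leqslant k\Big\}
=\sup_{\omega>0}\ \lambda_k(\omega g)\int_M\omega.
\end{equation}
By~\cite{KNPP1} we have $\Lambda_k(S^2)=8\pi k$. Hence
\begin{equation}
\label{sphere}
\int_{S^2}W\leqslant 8\pi N(W)\qquad\text{for every }W\in L^\infty(S^2);
\end{equation}
when $N(W)=0$ this follows by testing with a constant.

From now on $M=\HH/\Gamma$ is hyperbolic. We fix a real orthonormal basis $(\varphi_i)$ of $L^2(M)$ with $D\varphi_i=z_i\varphi_i$. Conditions~(b) and~(c) imply, see~\cite{7}, that
\begin{equation}
\label{planch}
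A_j^{-1}\#\{i:z_i\leqslant\nu\}\longrightarrow\PP(\nu)\qquad\text{for every }\nu.
\end{equation}
In particular, $z_{k_j}\to\Theta(t)$ when $k_j/A_j\to t>0$. This is the lower bound in Theorem~A. Since $\PP'(1/4+r^2)=\tanh(\pi r)/4\pi$, the function $\PP$ is convex on $\mathbf R$, and
\begin{equation}
\label{dens}
\frac r8\leqslant\PP'\Big(\frac14+r^2\Big)\leqslant\frac r4,\qquad
\frac{r^3}{12}\leqslant\PP\Big(\frac14+r^2\Big)\leqslant\frac{r^3}6
\qquad\text{for }0\leqslant r\leqslant\frac12.
\end{equation}

Mean values and Sobolev norms are normalised by the area:
$$
\av u=\frac1A\int_Mu,\qquad\norm u=\av{u^2}^{1/2},\qquad
\norm u_{\pm4}=\norm{(1+D)^{\pm2}u}.
$$
For $Z\in L^\infty(M)$ let $[Z]$ be the supremum of the $L^1$-norms of its lift over unit discs in $\HH$. Averaging over the centres of the discs, we get
\begin{equation}
\label{local}
\int_S\abs Z\leqslant C[Z]\abs{S_1}\qquad\text{for any measurable }S\subset M.
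\end{equation}

\begin{lemma}
\label{sob}
On every closed hyperbolic surface the following inequalities hold:
\begin{itemize}
\item[(i)] $\norm{(1+D)^{-4}Z}_{C^4}\leqslant C[Z]$ and $\norm Z_{-4}\leqslant C[Z]$;
\item[(ii)] $\norm{\psi u}_{\pm4}\leqslant C\norm\psi_{C^4}\norm u_{\pm4}$.
\end{itemize}
\end{lemma}
\begin{proof}
Gaussian bounds for the heat kernel of $\HH$ and its derivatives give
$$
\abs{\nabla^le^{-\tau D}Z}\leqslant C[Z](1+\tau^{-1-l/2}),\qquad 0\leqslant l\leqslant 4,
$$
for $\tau\leqslant1$. The maximum principle and the semigroup property extend this to all $\tau$. Integration against $\tau^3e^{-\tau}d\tau/6$ yields the first bound in~(i). The second follows from it and~\eqref{local}, since $\norm Z_{-4}^2=\av{Z(1+D)^{-4}Z}$.

Integrating by parts and commuting covariant derivatives, one sees that $\norm u_4$ is equivalent to $\sum_{l\leqslant4}\norm{\nabla^lu}$. The constants are absolute because the curvature equals $-1$. The Leibniz rule now gives~(ii) for the positive sign, and duality gives it for the negative one.
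\end{proof}

\subsection{Examples}
\label{examples}
The principal congruence covers of a closed arithmetic surface, with levels tending to infinity, form an admissible sequence. Indeed, their injectivity radii tend to infinity, and they have a uniform spectral gap. Theorem~A also applies to most points of the moduli space.

\begin{corollary}
\label{random}
There are absolute constants $c,t_0>0$ such that the following holds for each $t\in(0,t_0]$. Let $M$ be a Weil--Petersson random surface of genus $\gamma$, so that $A=4\pi(\gamma-1)$, and let $k=\lfloor tA\rfloor$. Then
$$
\abs{\Lambda_k(M)/A-\Theta(t)}\leqslant2\exp(-ct^{-1/6})
$$
with probability tending to one as $\gamma\to\infty$.
\end{corollary}
\begin{proof}
By~\cite{Mi,Mo} there are $\beta>0$ and $R_\gamma\to\infty$ such that, with probability tending to one, $M$ satisfies~(a) and $\abs{\{\inj<R_\gamma\}}\leqslant A/R_\gamma$. Also by~\cite{Mi}, the probability that the injectivity radius is less than a small number $\iota$ is at most $C\iota^2$. Outside these exceptional events any sequence of surfaces with $\gamma\to\infty$ is $\beta$-admissible. So Theorem~A gives the required inequality for all such surfaces once $\gamma$ is large. Its constants do not depend on $\iota$, and we let $\iota\to0$.
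\end{proof}

Next we show that the smallness of $t$ is essential. Let $r_*=(\log3)/2\pi$, so that $\tanh(\pi r_*)=1/2$, and put $t_*=\PP(1/4+r_*^2)$.

\begin{prop}
\label{threshold}
If $(M_j)$ is admissible and $k_j/A_j\to t>t_*$, then
$$
\liminf_{j\to\infty}\Lambda_{k_j}(M_j)/A_j\geqslant\Theta(t_*)+8\pi(t-t_*)>\Theta(t).
$$
\end{prop}
\begin{proof}
Colbois and El Soufi~\cite{CE} proved that $\Lambda_{k+1}\geqslant\Lambda_k+8\pi$. Thus $\Lambda_k\geqslant Az_l+8\pi(k-l)$ for $1\leqslant l\leqslant k$. Take $l=\lfloor t_*A\rfloor$ and use~\eqref{planch}. The strict inequality holds because $\Theta'=4\pi/\tanh(\pi r)<8\pi$ for $r>r_*$.
\end{proof}

\section{Proof of Theorem~A: the test functions}
\label{test}
In this section $M$ is any closed hyperbolic surface, and $W\geqslant0$ is a bounded function with $\av W=\lambda\in[1/4,1/2]$.

\subsection{Removing the concentration set}
\begin{lemma}
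\label{cut}
There are an open set $\Omega\subset M$, a number $m\in[0,1]$, and a Lipschitz function $\chi:M\to[0,1]$ vanishing on $\Omega$ such that
\begin{itemize}
\item[(i)] $N(W,\Omega)\geqslant c_1mA$, where $c_1>0$ is an absolute constant;
\item[(ii)] $\int_{\{\chi<1\}}(1+W)\leqslant CmA$ and $\abs{\nabla\chi}\leqslant C$;
\item[(iii)] $[\chi^2W]\leqslant C$.
\end{itemize}
\end{lemma}
\begin{proof}
Fix an absolute constant $\rho\in(0,1)$ such that $6\rho$ is less than the Margulis constant of $\HH$. Then every ball $B(x,3\rho)\subset M$ embeds isometrically in the quotient of $\HH$ by a cyclic group, possibly trivial. Hence it embeds conformally in $S^2$.

Let $0\leqslant\eta\leqslant 1$ have compact support in this ball, equal one on $B(x,2\rho)$, and satisfy $\abs{\nabla\eta}\leqslant C$. For a smooth function $v$ on $S^2$ we have
$$
\frac12Q_W(\eta v)\leqslant\int_{S^2}\abs{\nabla v}^2-\int_M\Big(\frac12W\eta^2-\abs{\nabla\eta}^2\Big)v^2.
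$$
The right-hand side is the form of a bounded potential on $S^2$, and its index is at most $N(W,B(x,3\rho))$. By~\eqref{sphere},
\begin{equation}
\label{ball}
\int_{B(x,2\rho)}W\leqslant16\pi N(W,B(x,3\rho))+C\abs{B(x,3\rho)}.
\end{equation}

For a number $K\geqslant1$, to be chosen, define
$$
S=\Big\{x\in M:\int_{B(x,\rho)}W>K\abs{B(x,\rho)}\Big\},\qquad
\Omega=S_{3\rho},\qquad m=\frac1A\int_{S_\rho}W.
$$
Let $\chi$ vanish on $S_{3\rho}$, equal one outside $S_{4\rho}$, and be linear in the distance to $S$ in between. If $S$ is empty, then $\chi=1$ and $m=0$.

Take a maximal $\rho$-separated set $(x_i)$ in $S$. By the Bishop--Gromov inequality, the balls $B(x_i,3\rho)$ split into at most $C$ families of disjoint balls, and
\begin{equation}
\label{vol}
\abs{S_{5\rho}}\leqslant\sum_i\abs{B(x_i,6\rho)}\leqslant C\sum_i\abs{B(x_i,\rho)}\leqslant CK^{-1}mA,
\end{equation}
with $C$ independent of $K$. The balls $B(x_i,2\rho)$ cover $S_\rho$, and indices on disjoint balls add up. Summing~\eqref{ball}, we obtain
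$$
mA\leqslant CN(W,\Omega)+CK^{-1}mA.
$$
Now fix $K$ so large that the last term is at most $mA/2$. This proves~(i).

Cover $S_{4\rho}\backslash S_\rho$ by $\rho$-balls centred at a maximal $\rho$-separated subset of it. These centres are not in $S$, so the integral of $W$ over this set is at most $CK\abs{S_{5\rho}}$. Together with~\eqref{vol} this gives~(ii).

Finally, let $\tilde x\in\HH$ project to $x$, and let $q$ be the number of elements of $\Gamma$ moving $\tilde x$ by less than $2\rho$. A point of $B(x,\rho)$ has at most $q$ lifts in the disc $B(\tilde x,\rho)$, and at least $q$ lifts in $B(\tilde x,3\rho)$. The second property gives $q\abs{B(x,\rho)}\leqslant C$. If $\chi$ does not vanish identically on $B(x,\rho)$, then $x\notin S$. In that case the integral of the lift of $W$ over $B(\tilde x,\rho)$ is at most $qK\abs{B(x,\rho)}\leqslant C$. This proves~(iii).
\end{proof}

We decompose the potential accordingly:
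\begin{equation}
\label{decomp}
W=\lambda+X+Y,\qquad X=\chi^2(W-\lambda),\qquad\varepsilon=\norm X_{-4}.
\end{equation}
Since $\av X=-\av Y$, Lemmas~\ref{cut} and~\ref{sob} give
\begin{equation}
\label{XY}
[X]\leqslant C,\qquad\varepsilon\leqslant C,\qquad\abs{\av X}\leqslant\av{\abs Y}\leqslant Cm.
\end{equation}
The two numbers $\varepsilon$ and $m$ measure how far $W$ is from a constant.

\subsection{The second order gain}
Our test functions have the form $wf$, where $f$ is a combination of low Laplace eigenfunctions and the weight $w$ is adapted to the potential. Integrating the identity $\abs{\nabla(wf)}^2=\nabla(w^2f)\cdot\nabla f+f^2\abs{\nabla w}^2$, valid for Lipschitz $w$ and smooth $f$, we get
\begin{equation}
\label{form}
Q_W(wf)=\int_Mw^2f\,(D-\lambda)f-\int_MUf^2,\qquad U=w^2(W-\lambda)-\abs{\nabla w}^2.
\end{equation}

\begin{lemma}
\label{weight}
There are an absolute constant $\kappa>0$ and a Lipschitz function $w$ with $\frac34\chi\leqslant w\leqslant\frac54\chi$ such that
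$$
\av U\geqslant\kappa\varepsilon^2-Cm,\qquad[U]\leqslant C,\qquad
\norm U_{-4}^2+\norm{w^2-1}^2\leqslant C(\varepsilon^2+m).
$$
\end{lemma}
\begin{proof}
Put $\psi=(1+D)^{-4}X$. Then $\norm\psi_4=\varepsilon$ and $\av{\psi X}=\varepsilon^2$. By Lemma~\ref{sob} we also have $\norm\psi_{C^4}\leqslant C$. Let $w=\chi(1+\kappa\psi)$, where $\kappa\leqslant1$ is small enough to ensure $\kappa\abs\psi\leqslant1/4$. Then
$$
U=(1+\kappa\psi)^2X-\abs{\nabla w}^2,\qquad\abs{\nabla w}\leqslant C,\qquad
\av{\abs{\nabla w}^2}\leqslant2\kappa^2\varepsilon^2+Cm,
$$
where we used Lemma~\ref{cut}(ii). In particular, $[U]\leqslant C$. By Lemma~\ref{sob}(ii) we have $\abs{\av{\psi^2X}}\leqslant\norm{\psi^2}_4\norm X_{-4}\leqslant C\varepsilon^2$. Hence, by~\eqref{XY},
$$
\av U\geqslant2\kappa\varepsilon^2-C\kappa^2\varepsilon^2-Cm,
$$
with $C$ independent of $\kappa$. We fix $\kappa$ so that $C\kappa\leqslant1$. Lemma~\ref{sob}(ii) and the boundedness of $\nabla w$ give
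$$
\norm U_{-4}\leqslant C\varepsilon+\norm{\abs{\nabla w}^2}\leqslant C\varepsilon+C\norm{\nabla w}
\leqslant C(\varepsilon^2+m)^{1/2}.
$$
The remaining bound follows from $\abs{w^2-1}\leqslant C\abs\psi+C(1-\chi)$.
\end{proof}

\section{Proof of Theorem~A: counting the eigenvalues}
Throughout this section $(M_j)$ is a $\beta$-admissible sequence. We often drop the index $j$.

\subsection{Matrix elements between low eigenfunctions}
For a function $Z$ on $M$ we write $Z_{il}=\int_MZ\varphi_i\varphi_l$. The following lemma is the only place where the spectral gap is used. The important feature is that the Plancherel mass of $h$ appears {\it squared}.

\begin{lemma}
\label{mixing}
Let $Z=Z_j\in L^\infty_0(M_j)$ satisfy $\sup_j[Z_j]<\infty$, and let $h\geqslant0$ be a continuous function on $[0,\infty)$ supported in $[0,2]$. Then
$$
\frac1A\sum_{i,l}h(z_i)h(z_l)Z_{il}^2\leqslant C\norm Z_{-4}^2\Big(\int h\,d\PP\Big)^2+o(1)
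\qquad\text{as }j\to\infty.
$$
\end{lemma}
\begin{proof}
{\it Step 1: triple products.} Let $\Phi_z$ be the radial function on $\HH$ that satisfies $D\Phi_z=z\Phi_z$ and equals one at the origin. Let $d$ be the distance to the origin, and define $\theta\in(0,1/2]$ by $\theta(1-\theta)=\beta$. The standard bounds for spherical functions are
$$
\abs{\Phi_x}\leqslant C(1+d)e^{-d/2}\quad\text{for }x\geqslant\frac14,\qquad
\abs{\Phi_z}\leqslant\Phi_\beta\leqslant C(1+d)e^{-\theta d}\quad\text{for }z\geqslant\beta.
$$
By interior elliptic estimates, the same bounds hold for derivatives of order at most eight, with additional factors $(1+x)^5$ and $(1+z)^5$ respectively. The area element grows like $e^d$. So for $x,y\geqslant1/4$ and $z\geqslant\beta$ the integral
$$
T(x,y,z)=\int_{\HH}\Phi_x\Phi_y\Phi_z
$$
has an integrable majorant independent of $x,y,z$, and we may integrate by parts in it. Thus $(1+z)^4T=\int\Phi_z\,(1+D)^4(\Phi_x\Phi_y)$, and
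\begin{equation}
\label{triple}
\abs{T(x,y,z)}\leqslant C(1+x)^5(1+y)^5(1+z)^{-4}.
\end{equation}
Define
$$
v_j(x,y)=\frac1A\sum_{i\geqslant1}T(x,y,z_i)\Big(\int_MZ\varphi_i\Big)^2.
$$
Since $z_i\geqslant\beta$ for $i\geqslant1$, inequality~\eqref{triple} gives
\begin{equation}
\label{v}
\abs{v_j(x,y)}\leqslant C(1+x)^5(1+y)^5\norm Z_{-4}^2.
\end{equation}
Consider the following two measures on $[0,\infty)^2$:
$$
\sigma_j=\frac1A\sum_{i,l}Z_{il}^2\,\delta_{(z_i,z_l)},\qquad
\sigma_j'=v_j(x,y)\,d\PP(x)\,d\PP(y).
$$
By~\eqref{v} it suffices to show that the integral of $h(x)h(y)$ against $\sigma_j-\sigma_j'$ tends to zero.

\smallskip\noindent
{\it Step 2: Laplace transforms.} Fix $\tau,\tau'>0$. The heat kernel of $\HH$ is the radial function $p_\tau=\int e^{-\tau x}\Phi_x\,d\PP(x)$, and the heat kernel of $M$ is $P_\tau(\xi,\zeta)=\sum_{\alpha\in\Gamma}p_\tau(\xi,\alpha\zeta)$; see~\cite{Bu}. Expanding in eigenfunctions, we have
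\begin{equation}
\label{laplace}
\int e^{-\tau x-\tau'y}d\sigma_j=\frac1A\iint_{M\times M}Z(\xi)Z(\zeta)
\sum_{\alpha,\alpha'\in\Gamma}p_\tau(\xi,\alpha\zeta)\,p_{\tau'}(\xi,\alpha'\zeta).
\end{equation}
The terms with $\alpha=\alpha'$ form the periodisation of the radial kernel $p_\tau p_{\tau'}$. By Selberg's principle, the corresponding operator multiplies $\varphi_i$ by $\int_{\HH}p_\tau p_{\tau'}\Phi_{z_i}$. As $Z$ is orthogonal to $\varphi_0$, Fubini's theorem shows that these terms contribute exactly $\int e^{-\tau x-\tau'y}d\sigma_j'$.

We claim that the terms with $\alpha\ne\alpha'$ contribute $o(1)$. By~(b), the kernels $P_\tau$ and $P_{\tau'}$ are bounded uniformly in $j$. Hence the integral of $\abs{Z(\zeta)}P_\tau P_{\tau'}$ in $\zeta$ is bounded uniformly in $j$ and $\xi$. The injectivity radius is $1$-Lipschitz, so by~\eqref{local} and~(c) the points $\xi$ with $\inj(\xi)<R$ contribute $o(1)$ for each fixed $R$.

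If $\inj(\xi)\geqslant R$ and $\alpha\ne\alpha'$, then one of the points $\alpha\zeta$, $\alpha'\zeta$ lies outside the disc $B(\xi,R)\subset\HH$. For such $\xi$ the integral in $\zeta$ of the terms in question is bounded by a constant multiple of
$$
\int_{\HH\backslash B(\xi,R)}\abs{Z(\zeta)}\,\big(p_\tau(\xi,\zeta)+p_{\tau'}(\xi,\zeta)\big)\,d\zeta.
$$
Since $[Z_j]$ is bounded, this tends to zero as $R\to\infty$, uniformly in $j$ and $\xi$. The means $\av{\abs{Z_j}}$ are bounded, and the claim follows.

\smallskip\noindent
{\it Step 3: approximation.} The measures $e^{-x-y}\sigma_j'$ have bounded total variations by~\eqref{v} and Lemma~\ref{sob}(i). The same holds for the positive measures $e^{-x-y}\sigma_j$, by Step~2. That step also shows that the difference of these two measures tends to zero on every polynomial in $e^{-x}$ and $e^{-y}$. The function $h(x)h(y)e^{x+y}$ is a uniform limit of such polynomials, and the lemma follows.
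\end{proof}

\subsection{The lower bound for the index}
\label{count}
\begin{prop}
\label{index}
There are constants $r_0,c_0,c>0$, depending only on $\beta$, with the following property. Let $0<r\leqslant r_0$, and put
$$
\lambda=\frac14+r^2,\qquad\delta(r)=\exp(-c_0r^{-1/2}).
$$
Let $W_j\geqslant0$ be bounded functions on $M_j$ with $\av{W_j}=\lambda$. Suppose that the numbers $\varepsilon_j$ and $m_j$, assigned to them in Sect.~\ref{test}, converge to $\varepsilon$ and $m$. Then
$$
\liminf_{j\to\infty}\frac{N(W_j)}{A_j}\geqslant\PP(\lambda)+cr\min\{\varepsilon^2+m,\,r^2\}-\delta(r).
$$
\end{prop}
Since $\varepsilon_j$ and $m_j$ are bounded, the convergence hypothesis always holds along a subsequence.

\begin{proof}
Denote the lower limit by $L$. If $m>r^2$, then Lemma~\ref{cut}(i) and~\eqref{dens} give $L\geqslant c_1r^2\geqslant\PP(\lambda)+r^3$, provided $r_0$ is small. So we assume that $m\leqslant r^2$.

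Take $w$ and $U$ from Lemma~\ref{weight}, and separate their mean values:
$$
a=\av{w^2},\qquad b=w^2-a,\qquad Z=U-\av U.
$$
For small $r_0$ and large $j$, Lemma~\ref{cut}(ii) shows that $\chi=1$ on at least half of the area. Thus $1/4\leqslant a\leqslant2$. By Lemma~\ref{weight} there is a constant $C_1$ such that
$$
\lambda+\frac{\av U}a\geqslant\mu_j:=\lambda+\frac\kappa2\varepsilon_j^2-C_1m_j.
$$
Formula~\eqref{form} therefore yields
\begin{equation}
\label{form2}
Q_W(wf)\leqslant-a\int_Mf(\mu_j-D)f+\int_Mbf(D-\lambda)f-\int_MZf^2.
\end{equation}
Put $s=\kappa\varepsilon^2/2$ and $\mu=\lim\mu_j=\lambda+s-C_1m$. Fix a level $\nu<\mu$ with $\nu\leqslant1$. For large $j$ consider the functions
$$
f=\sum_{z_i\leqslant\nu}(\mu_j-z_i)^{-1/2}y_i\varphi_i,\qquad y_i\in\mathbf R.
$$
In the variables $y=(y_i)$ the right-hand side of~\eqref{form2} equals $-a\abs y^2+y\cdot By$, where $B$ is the symmetric matrix
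$$
B_{il}=\frac{\big(\frac12(z_i+z_l)-\lambda\big)b_{il}-Z_{il}}{(\mu_j-z_i)^{1/2}(\mu_j-z_l)^{1/2}}.
$$
At most $16\sum B_{il}^2$ eigenvalues of $B$ are greater than or equal to $1/4$. So the form $y\mapsto Q_W(wf)$ is negative definite on a subspace of codimension at most $16\sum B_{il}^2$. On this subspace the map $y\mapsto wf$ is automatically injective. The functions $wf$ vanish on $\Omega$, and hence are $Q_W$-orthogonal to $H^1_0(\Omega)$. We conclude that
\begin{equation}
\label{sum}
N(W)\geqslant N(W,\Omega)+\#\{i:z_i\leqslant\nu\}-16\sum_{i,l}B_{il}^2.
\end{equation}

By Lemma~\ref{weight}, both $b$ and $Z$ satisfy the hypotheses of Lemma~\ref{mixing}, and
$$
\norm b_{-4}^2+\norm Z_{-4}^2\leqslant C(\varepsilon_j^2+m_j).
$$
The coefficient of $b_{il}$ in the numerator of $B_{il}$ is at most one in absolute value. Apply Lemma~\ref{mixing} with a function $h$ that is strictly greater than $(\mu-x)^{-1}$ on $[0,\nu]$. For large $j$ it also exceeds $(\mu_j-x)^{-1}$ there. Since $d\PP$ has no atoms, $\int h\,d\PP$ can be made arbitrarily close to
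$$
I=\int_{x\leqslant\nu}\frac{d\PP(x)}{\mu-x}.
$$
Dividing~\eqref{sum} by $A$ and using Lemma~\ref{cut}(i) and~\eqref{planch}, we arrive at
\begin{equation}
\label{main}
L\geqslant c_1m+\PP(\nu)-C(\varepsilon^2+m)I^2.
\end{equation}
It remains to choose $\nu$. Put $C_2=2(C_1+2)$.

\smallskip\noindent
{\it The case $s\leqslant C_2r^2$.} Take $\nu=\mu-\delta$, where $\delta=\delta(r)$. Here $\mu\leqslant1/4+Cr^2\leqslant1/2$, so~\eqref{dens} gives
\begin{equation}
\label{log}
I\leqslant Cr\log(1/\delta)=Cc_0r^{1/2}.
\end{equation}
By the convexity of $\PP$ and~\eqref{dens},
$$
\PP(\nu)\geqslant\PP(\lambda)+\PP'(\lambda)(s-C_1m-\delta)
\geqslant\PP(\lambda)+\frac{\kappa r\varepsilon^2}{16}-C_1rm-\delta.
$$
Thus~\eqref{main} implies
$$
L\geqslant\PP(\lambda)+\Big(\frac\kappa{16}-Cc_0^2\Big)r\varepsilon^2+\big(c_1-C_1r-Cc_0^2r\big)m-\delta,
$$
where $C$ does not depend on $c_0$. Choose first $c_0$ and then $r_0$ so small that the two brackets are at least $\kappa/32$ and $c_1/2$. This gives the claim.

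\smallskip\noindent
{\it The case $s>C_2r^2$.} Take $\nu=\lambda+2r^2$. Then $\mu-\nu\geqslant s-(C_1+2)r^2\geqslant s/2$, and hence $I\leqslant2\PP(\nu)/s\leqslant Cr^3/s$. Since $\varepsilon^2+m\leqslant Cs$, the last term in~\eqref{main} is at most $Cr^6/s\leqslant Cr^4$. By convexity and~\eqref{dens} we have $\PP(\nu)\geqslant\PP(\lambda)+r^3/4$. So $L\geqslant\PP(\lambda)+r^3/8$ when $r_0$ is small.
\end{proof}

\subsection{End of the proofs}
Write $\Theta(t)=1/4+r_t^2$. By~\eqref{dens}, the number $r_t$ is comparable with $t^{1/3}$. We take $t_0$ so small that $2r_t\leqslant r_0$, and decrease it further below.

\begin{proof}[Proof of Theorem~A]
The lower bound was noted after~\eqref{planch}. For the upper bound put
$$
\eta=16\,r_t^{-1}\delta(2r_t),\qquad\lambda=\Theta(t)+\eta=\frac14+r^2.
$$
For suitable $c$ and $t_0$ we have $\eta\leqslant\exp(-ct^{-1/6})$ and $r\leqslant2r_t$. Suppose that $\Lambda_{k_j}(M_j)>\lambda A_j$ along a subsequence. By~\eqref{equiv} there are conformal factors $\omega_j$ with $\av{\omega_j}=1$ and $\lambda_{k_j}(\omega_jg_j)\geqslant\lambda$. The potentials $W_j=\lambda\omega_j$ then satisfy $N(W_j)\leqslant k_j$. Apply Prop.~\ref{index} along a further subsequence. By the convexity of $\PP$ and~\eqref{dens}, we get
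$$
t\geqslant\PP(\lambda)-\delta(r)\geqslant t+\frac{r_t\eta}8-\delta(2r_t)=t+\delta(2r_t),
$$
which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~B]
Choose $r\in(r_t/2,r_t)$ so close to $r_t$ that $\lambda=1/4+r^2$ satisfies $t-\PP(\lambda)\leqslant\delta(r)$. For large $j$ the potentials $W_j=\lambda\omega_j$ have $N(W_j)\leqslant k_j$. By Prop.~\ref{index}, every limit point $(\varepsilon,m)$ of the sequence $(\varepsilon_j,m_j)$ satisfies
$$
cr\min\{\varepsilon^2+m,\,r^2\}\leqslant2\delta(r).
$$
For small $t_0$ we have $2\delta(r)<cr^3$, and therefore $\varepsilon^2+m\leqslant C\delta(r)/r$. The heat operator is a contraction in $L^1$, and $\norm{e^{-D}X}\leqslant C\norm X_{-4}$. So~\eqref{decomp} and~\eqref{XY} give
$$
\lambda\av{\abs{e^{-D}\omega_j-1}}\leqslant\norm{e^{-D}X_j}+\av{\abs{Y_j}}\leqslant C(\varepsilon_j+m_j).
$$
The upper limit of the right-hand side is at most $C(\delta(r)/r)^{1/2}$. This proves the theorem, after decreasing $c$ and $t_0$.
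\end{proof}

\section{Final remarks}

\noindent
{\it 1.~} The error term in Theorems~A and~B comes only from the logarithm in~\eqref{log}. Prop.~\ref{index} shows that a potential is strictly worse than a constant as soon as $\varepsilon^2+m$ exceeds $C\delta(r)/r$. The argument does not decide what happens for smaller perturbations.

\medskip
\noindent
{\it 2.~} The vanishing of the Plancherel density at the bottom of the spectrum is essential. A bubble uses one eigenvalue to carry the mass $8\pi$, while the constant potential uses one eigenvalue for the additional mass $1/\PP'$. On a flat torus the corresponding number is $4\pi$ at every level, and the flat metric is asymptotically worse than a collection of spheres by a factor of two.

\medskip
\noindent
{\it 3.~} Theorem~A and Prop.~\ref{threshold} suggest a complete answer for admissible sequences. We expect, but have not proved, that $\Lambda_{k_j}(M_j)/A_j$ tends to $\Theta(t)$ for $0<t\leqslant t_*$, and to $\Theta(t_*)+8\pi(t-t_*)$ for $t\geqslant t_*$. Concentration would then begin exactly at $t_*$.

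\end{document}
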